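\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{facts}[thm]{Facts}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\Ad{\operatorname{Ad}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\vol{\operatorname{vol}}
\newcommand\diag{\operatorname{diag}}
\newcommand\pr{\operatorname{pr}}
\newcommand\SU{\operatorname{SU}}
\newcommand\Or{\operatorname{O}}
\newcommand\GL{\operatorname{GL}}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}

\begin{document}

\title{Compact Riemannian manifolds with almost parallel curvature tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
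\maketitle

\begin{abstract}
We prove an analogue of the almost flat manifold theorem for symmetric spaces. A closed Riemannian manifold with bounded diameter, Ricci curvature bounded below and $\nabla R$ sufficiently small is diffeomorphic to the quotient of an iterated principal torus bundle over a locally symmetric space by a free action of a finite extension of a torus. Nothing is assumed about the volume or the fundamental group, and there is no upper curvature bound. For aspherical manifolds we obtain a necessary and sufficient condition. Examples show that neither the torus nor the Ricci bound can be omitted.
\end{abstract}

\section{Introduction}

A Riemannian manifold is locally symmetric if its local geodesic reflections are isometries. There are two classical ways to recognize this property. One uses Killing fields: every tangent vector must be the value of a local Killing field whose covariant derivative vanishes at that point. The other is Cartan's equation $\nabla R=0$. Each of them suggests a way to measure the distance of a manifold from the symmetric spaces, and raises the problem of describing the manifolds for which this distance is small.

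The first criterion leads to the co-index of symmetry of Olmos, Reggiani and Tamaru \cite{ORT}. Berndt, Olmos and Reggiani \cite{BOR} showed that it bounds the dimension of a compact, simply connected homogeneous space without symmetric factor, and classified the irreducible such spaces of co-index at most three; see \cite{COR} for recent work. The co-index only sees exact symmetries, and these are destroyed by a generic perturbation of the metric. The second criterion gives a measure that is stable under perturbations, namely the scale invariant number $d^3\max|\nabla R|$, where $d$ is the diameter.

Manifolds that are close to symmetric spaces in the sense of curvature have a long history. Cheeger \cite{Ch} proved comparison theorems with compact symmetric models, and Min-Oo and Ruh proved pinching theorems for models of compact type \cite{MR1} and of noncompact type \cite{MR2}. Katsuda \cite{Ka} showed that a manifold with $\nabla R$ small is diffeomorphic to a locally symmetric space, provided that the sectional curvature is bounded on both sides, the diameter is bounded above and the volume is bounded below. Without the volume bound this is false. Indeed, by the theorem of Gromov and Ruh \cite{Gr,Ru}, the manifolds that are close to the flat model are the infranilmanifolds. For nonpositively curved models the closest result is the fibration theorem of Fukaya and Yamaguchi \cite{FY}, which allows collapse and assumes two-sided curvature bounds.

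In this paper we treat all models at once, with no volume bound and no upper curvature bound. Our main result, Theorem \ref{main}, is the following.

\medskip
\noindent\emph{For all $n$ and $\Lambda$ there is $\varepsilon>0$ such that every closed Riemannian $n$-manifold with
\[
d^2\Ric\ge-\Lambda,\qquad d^3|\nabla R|\le\varepsilon
\]
is diffeomorphic to $P/A$. Here $P$ is an iterated principal torus bundle over a closed locally symmetric space $B$, and $A$ is a compact Lie group acting freely on $P$ by bundle automorphisms that cover isometries of $B$. The identity component of $A$ is a torus, and the number of components is bounded in terms of $n$ and $\Lambda$.}
\medskip

When $B$ is a point and $A$ is finite, these quotients are finitely covered by nilmanifolds, as in Gromov's theorem. The proof uses the collapsing theory of Cheeger, Fukaya and Gromov \cite{CFG}, and so it does not give a new proof of that theorem.

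We now describe the contents of the individual sections. Section 2 contains the definitions, three elementary lemmas and the results on smoothing and collapse that we quote.

Section 3 deals with the absence of an upper curvature bound. The curvature may be large on several widely separated scales. We show that the tangent bundle then splits into almost parallel distributions, one for each scale, and that these can be rescaled independently without losing control of the diameter. This only needs a bound on $\nabla R$, and it gives Theorem \ref{bounded}: a closed manifold with $d^2\Ric\ge-\Lambda$ and $d^3|\nabla R|\le\Lambda$ carries another metric with diameter one and sectional curvature bounded in terms of $n$ and $\Lambda$.

In Section 4 we pass to a limit. We obtain a symmetric space $X$ and a unimodular group $H$ of isometries of $X$ such that our manifolds are quotients by $H$ of nilmanifold bundles over $X$.

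In Section 5 we determine the structure of $H$ and prove Theorem \ref{main}.

Section 6 treats two special cases. By Theorem \ref{asph}, a closed aspherical manifold is almost symmetric if and only if it is of the form $P/A$ with $A$ finite and $B$ of noncompact type. By Theorem \ref{simply}, a simply connected one is a torus quotient of a homogeneous torus bundle over a symmetric space of compact type. This yields a pointwise pinching theorem whose constant depends only on the dimension.

In Section 7 we give two examples. The first consists of compact homogeneous spaces for which $A$ cannot be chosen finite. The second is a graph manifold of dimension three that has metrics with $d^3|\nabla R|\to0$ and is not of the form $P/A$. Thus, in contrast with the almost flat case, the constant $\varepsilon$ cannot depend on the dimension alone.

\section{Preliminaries and basic results}

Closed manifolds are connected, and $n\ge2$. We write $I(X)$ for the isometry group of $X$ and $G^o$ for the identity component of a Lie group $G$. Tensors carry the Hilbert--Schmidt norm. The symbols $X_+$ and $X_-$ denote simply connected symmetric spaces of compact and of noncompact type. Either of them may be a point.

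\begin{defin}
A closed Riemannian manifold of diameter $d$ is \emph{$(\Lambda,\varepsilon)$-symmetric} if $d^2\Ric\ge-\Lambda$ and $d^3|\nabla R|\le\varepsilon$ everywhere. A closed smooth manifold is \emph{almost symmetric} if, for some $\Lambda$, it has a $(\Lambda,\varepsilon)$-symmetric metric for every $\varepsilon>0$.
\end{defin}

A \emph{torus tower} over $B$ is a sequence $P=P_l\to\dots\to P_0=B$ of principal bundles whose structure groups are tori. An \emph{automorphism} of the tower is a diffeomorphism of $P$ that descends to every $P_j$ and normalizes the action of every structure group.

\begin{defin}\label{model}
A \emph{model} is a manifold $P/A$, where
\begin{enumerate}[(i)]
\item $P$ is a torus tower over a closed locally symmetric manifold $B=\Gamma\backslash(X_+\times X_-)$;
\item $A$ is a compact Lie group acting freely on $P$ by automorphisms that induce isometries of $B$;
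\item $A^o$ is a torus in $I(X_+)$ that centralizes $\Gamma$, and it acts on $B$ in the natural way.
\end{enumerate}
\end{defin}

\begin{lem}\label{converse}
A model with $A$ finite is almost symmetric. The metrics can be chosen with uniformly bounded curvature and diameter.
\end{lem}

\begin{proof}
Suppose that $g$ is an $A$-invariant metric on $P_{j-1}$. By averaging, choose an $A$-invariant connection $\omega$ on $P_j\to P_{j-1}$ and an $A$-invariant inner product on the Lie algebra of the structure group. The metric $g+t^2|\omega|^2$ on $P_j$ is $A$-invariant. In a local trivialization, with the fibre coordinates $y$ rescaled by $t$, it has the form $g+|dy+t\sigma|^2$ for a fixed form $\sigma$ on the base. As $t\to0$ this converges smoothly to a product with a flat metric. Hence $\max|R|$, $\max|\nabla R|$ and the diameter converge to their values on $P_{j-1}$. Starting from $B$, the lemma follows by induction.
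\end{proof}

\begin{lem}\label{asphmodel}
If a model $P/A$ is aspherical, then $X_+$ is a point and $A$ is finite.
\end{lem}

\begin{proof}
Since $A^o$ is a torus, $P$ is aspherical. The fibre of $P\to B$ is aspherical too, so $\pi_k(X_+)=\pi_k(B)=0$ for $k\ge3$. A closed simply connected manifold with this property is a point, because a nontrivial $K(\pi,2)$ has homology in infinitely many degrees. Now (iii) shows that $A^o$ is trivial.
\end{proof}

\begin{lem}\label{lattice}
Let $\Pi$ be a finitely generated group, let $\rho_i:\Pi\to\GL(b,\ZZ)$ be homomorphisms, and let $|\cdot|_i$ be norms on $\RR^b$. Suppose that there is a constant $c$ such that the operator norms satisfy $\limsup_i|\rho_i(\gamma)|_i<c$ for each $\gamma\in\Pi$. Then, along a subsequence, all elements of $\rho_i(\Pi)$ that are congruent to the identity modulo $3$ are unipotent.
\end{lem}

\begin{proof}
Let $m_1\le\dots\le m_b$ be the successive minima of $\ZZ^b$ for $|\cdot|_i$, realized by vectors $v_1,\dots,v_b$. Let $V_s$ be the span of $v_1,\dots,v_s$. We may assume that each ratio $m_{s+1}/m_s$ converges in $[1,\infty]$. Call $s$ a gap if the limit is infinite, or if $s\in\{0,b\}$. Lattice vectors outside $V_s$ have norm at least $m_{s+1}$. So if $s$ is a gap and $i$ is large, the generators of $\Pi$ preserve $V_s$.

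Let $s<s'$ be consecutive gaps. Give $V_{s'}/V_s$ the quotient norm divided by $m_{s'}$. This space is spanned by lattice vectors of norm at most $1$. Its nonzero lattice vectors have norm at least $(m_{s+1}-sm_s)/m_{s'}$, which is bounded away from zero. Hence the number of lattice automorphisms of $V_{s'}/V_s$ of norm at most $c$ is bounded by an integer $q$ independent of $i$. For large $i$, all words of length at most $q$ in the generators and their inverses have norm at most $c$. So the ball of radius $q$ in the image of $\Pi$ in $\GL(V_{s'}/V_s)$ has at most $q$ elements, and this image is finite. By Minkowski's lemma, an integer matrix of finite order that is congruent to the identity modulo $3$ is the identity. The assertion follows.
\end{proof}

We denote by $FM$ the orthonormal frame bundle of $M$, with its canonical metric. A nilmanifold is a compact quotient of a simply connected nilpotent Lie group by a lattice. Its affine maps are those induced by compositions of translations and automorphisms.

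\begin{facts}\label{facts}
Let $(M_i,g_i)$ be closed Riemannian $n$-manifolds.
\begin{enumerate}[\upshape(a)]
\item \emph{(\cite[Theorem 1.1]{PWY} and \cite[Theorem 1.12]{CFG})} Suppose that the weak harmonic $C^{0,1/2}$-norm of $g_i$ on the scale $s$ tends to zero as $s\to0$, uniformly in $i$. This means that, after rescaling by $1/s$, every point is the centre of an immersed harmonic chart on the unit ball in which the metric is $C^{0,1/2}$-close to the Euclidean one. Then for each $\eta>0$ there are metrics $g_i'$ with $e^{-\eta}g_i\le g_i'\le e^\eta g_i$ such that $|\nabla^kR|$ is bounded, uniformly in $i$, for every $k\ge0$.
\end{enumerate}
Suppose now that the diameter and each $|\nabla^kR|$, $k\ge0$, are bounded uniformly in $i$. Then the following holds for a subsequence.
\begin{enumerate}[\upshape(a)]
\setcounter{enumi}{1}
\item \emph{(\cite{Fu}; see also \cite[Section 5]{Lo})} There are a finite disjoint union $\Omega$ of Euclidean balls and exponential charts $\psi_i:\Omega\to M_i$, surjective already on a fixed compact subset, such that $\psi_i^*g_i$ converges smoothly. The limits of local maps $\tau_i$ with $\psi_i\circ\tau_i=\psi_i$ form a closed pseudogroup $\mathcal P$ of local isometries. A germ in $\mathcal P$ can be continued in $\mathcal P$ along any path, as long as the path and its image stay in $\Omega$. The local Killing fields whose flows belong to $\mathcal P$ form nilpotent Lie algebras. The quotient $Y=F\Omega/\mathcal P$ is a compact manifold, and it is the $\Or(n)$-equivariant Gromov--Hausdorff limit of $FM_i$.
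\item \emph{(\cite[Sections 2--4]{CFG}; see also \cite[Theorem 3.5]{Ro} and, for the higher derivatives, \cite[Section 3]{NT})} For large $i$ there are $\Or(n)$-equivariant fibre bundles $f_i:FM_i\to Y$ whose fibres are nilmanifolds, possibly points. The structure group is affine, and $\Or(n)$ acts by affine maps between the fibres. The $f_i$ realize the Gromov--Hausdorff convergence and have uniformly bounded derivatives of each order. Thus, in the charts $\psi_i$, they converge smoothly to the projection $F\Omega\to Y$.
\end{enumerate}
\end{facts}

\section{Almost parallel distributions}

Throughout this section $(M_i,g_i)$ is a sequence of closed $n$-manifolds with
\begin{equation}\label{hyp}
d=1,\qquad \Ric\ge-\Lambda,\qquad |\nabla R|\le\varepsilon_i\le\Lambda .
\end{equation}
We do not yet assume that $\varepsilon_i\to0$. We pass to subsequences freely, take $i$ large, and usually omit the index $i$. The letter $C$ stands for positive constants that do not depend on $i$ or on the point of $M$.

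Consider the linear map $\Phi(x)=(x,R(\cdot,\cdot)x)$ on $T_pM$, and let $1\le\mu_1\le\dots\le\mu_n$ be its singular values. Since $|\nabla\Phi|\le\varepsilon$, each $\mu_a$ varies by at most $\Lambda$ on $M$. We may assume that, at chosen base points, all $\mu_a$ and all ratios $\mu_a/\mu_b$ converge in $[0,\infty]$. Put the bounded $\mu_a$ into one group, possibly empty. Put two unbounded ones into the same group if their ratio has a finite nonzero limit. The corresponding sums of eigenspaces of $\Phi^*\Phi$ give a smooth orthogonal splitting
\[
TM=E_0\oplus E_1\oplus\dots\oplus E_r .
\]
There are numbers $1=\kappa_0<\kappa_1<\dots<\kappa_r$ with $\kappa_{j+1}/\kappa_j\to\infty$ such that, for unit vectors $x\in E_j$,
\begin{equation}\label{size}
|R(\cdot,\cdot)x|\le C\kappa_j\quad(j\ge0),\qquad |R(\cdot,\cdot)x|\ge\kappa_j/C\quad(j\ge1).
\end{equation}
Let $\pi_j$ be the orthogonal projection onto $E_j$. The connection $D=\sum_j\pi_j\circ\nabla\circ\pi_j$ preserves $g$ and the splitting. Write $\nabla=D+\alpha$, so that $\alpha=\sum_j(\nabla\pi_j)\pi_j$ and $\pi_j\alpha\pi_j=0$.

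\begin{lem}\label{alpha}
For $j\ne k$ we have $|\pi_k\alpha\pi_j|\le C\varepsilon/\kappa_{\max(j,k)}$.
\end{lem}

\begin{proof}
Let $e_a\in E_j$ and $e_b\in E_k$ be unit eigenvectors of $\Phi^*\Phi$. Differentiating $[\Phi^*\Phi,\pi_j]=0$ in a unit direction $z$ gives
\begin{align*}
|\mu_a^2-\mu_b^2|\,|\langle(\nabla_z\pi_j)e_a,e_b\rangle|
&=|\langle(\nabla_z\Phi)e_a,\Phi e_b\rangle+\langle\Phi e_a,(\nabla_z\Phi)e_b\rangle|\\
&\le\varepsilon(\mu_a+\mu_b).
\end{align*}
It remains to note that $|\mu_a-\mu_b|\ge\kappa_{\max(j,k)}/C$.
\end{proof}

Consider the components of $R$ in an orthonormal basis adapted to the splitting. A component is \emph{pure} if its four arguments lie in the same $E_j$, and \emph{mixed} otherwise. The next estimate is the key to this section. Its right hand side involves only the highest scale that occurs in the component, however large the other scales are.

\begin{lem}\label{mixed}
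If $E_j$ is the summand of highest index occurring in a mixed component of $R$, then this component is at most $C\varepsilon\kappa_j^{-1/2}$ in absolute value.
\end{lem}

\begin{proof}
Put $\pi=\sum_{k\ge j}\pi_k$, $\pi'=1-\pi$ and $\Psi(x,y)=\pi R(x,y)\pi'$. By the symmetries of $R$ and the first Bianchi identity, it suffices to show that $|\Psi|\le C\varepsilon\kappa_j^{-1/2}$.

The form $\Psi$ takes values in the bundle of homomorphisms from $\pi'TM$ to $\pi TM$. Let $\bar\nabla$ be the connection on this bundle obtained by projecting $\nabla$, coupled with $\nabla$ on the form arguments. Let $\beta=\pi\alpha\pi'$. The Codazzi equation says that $\Psi=d^{\bar\nabla}\beta$, and
\[
(\bar\nabla_z\Psi)(x,y)=\pi(\nabla_zR)(x,y)\pi'+\pi R(x,y)\beta_z-\beta_zR(x,y)\pi' .
\]
For $k\ge j$ we have $|\pi_k\beta|\le C\varepsilon/\kappa_k$ by Lemma \ref{alpha} and $|R(\cdot,\cdot)\pi_k|\le C\kappa_k$ by \eqref{size}. Also $|R(\cdot,\cdot)\pi'|\le C\kappa_j$. Therefore
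\begin{equation}\label{grad}
|\beta|\le C\varepsilon/\kappa_j,\qquad|\bar\nabla\Psi|\le C\varepsilon .
\end{equation}

Fix $p\in M$ and put $s=\kappa_j^{-1/2}$. Let $0\le\chi\le1$ be a Lipschitz function that equals $1$ on the ball $B_s(p)$, vanishes outside $B_{2s}(p)$ and satisfies $|d\chi|\le1/s$. Integrating by parts,
\begin{align*}
\int\chi^2|\Psi|^2=\int\langle d^{\bar\nabla}\beta,\chi^2\Psi\rangle
&\le C\int|\beta|\bigl(\chi^2|\bar\nabla\Psi|+\chi|d\chi||\Psi|\bigr)\\
&\le\frac12\int\chi^2|\Psi|^2+\frac{C\varepsilon^2}{\kappa_j}\vol B_{2s}(p).
\end{align*}
By the Bishop--Gromov inequality, $\vol B_{2s}(p)\le C\vol B_s(p)$. Hence $|\Psi|\le C\varepsilon s$ at some point of $B_s(p)$. By \eqref{grad} the same bound, with another constant, holds at $p$.
\end{proof}

We now rescale the summands separately. Choose $w_0\in\{1,\kappa_1\}$, with $w_0=1$ if $r=0$. Put $w_j=\kappa_j$ for $j\ge1$, and
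\[
\hat g=\sum_jw_j\,g|_{E_j},\qquad \delta=\varepsilon w_0^{-3/2}.
\]
We write $\|\cdot\|$ for norms taken with $\hat g$. The symbols $\nabla$ and $R$ still refer to $g$, and $R$ is regarded as a $(1,3)$-tensor. Let $R_j$ be the tensor formed by the pure components in $E_j$, and let $R^\circ=\sum_jR_j$. This is an algebraic curvature tensor for $\hat g$.

\begin{lem}\label{hat}
We have $\|R^\circ\|\le C$ and $\|\nabla\hat g\|+\|R-R^\circ\|+\|\nabla R^\circ\|\le C\delta$.
\end{lem}

\begin{proof}
When we pass to a $\hat g$-orthonormal basis, a component is multiplied by $w_j^{1/2}$ for an upper index in $E_j$, and by $w_j^{-1/2}\le w_0^{-1/2}$ for a lower index in $E_j$. Thus \eqref{size} gives $\|R_j\|\le C$, Lemma \ref{alpha} gives $\|\alpha\|\le C\delta$, and Lemma \ref{mixed} gives $\|R-R^\circ\|\le C\delta$. Since $D\hat g=0$, we get $\|\nabla\hat g\|\le C\delta$.

The tensor $D_zR_j$ consists of pure components of $D_zR=\nabla_zR-\alpha_z\cdot R$. The pure components of $\alpha_z\cdot R$ involve only mixed components of $R$. Hence $|DR_j|\le C\varepsilon$, and so $\|DR_j\|\le C\delta$. Finally, $\nabla R^\circ=DR^\circ+\alpha\cdot R^\circ$.
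\end{proof}

For $p\in M$, identify $T_pM$ with $\RR^n$ by an adapted $\hat g$-orthonormal basis. Let $\varphi$ be the exponential map of $\nabla$ at $p$.

\begin{lem}\label{charts}
There is a ball $\mathcal B$ around $0\in\RR^n$, independent of $i$ and $p$, on which $\varphi$ is a local diffeomorphism. The frame $e_1,\dots,e_n$ on $\mathcal B$ obtained by $\nabla$-parallel transport along rays satisfies
\[
|e_a-\partial_a|\le C|x|,\qquad|\hat g(e_a,e_b)-\delta_{ab}|\le C|x|,\qquad\|\nabla e_a\|\le C .
\]
If $\delta\to0$, then for any choice of points $p_i$ a subsequence of $\varphi^*\hat g$ converges uniformly to a locally symmetric metric. Its curvature tensor at $0$ is the limit of $R^\circ(p_i)$.
\end{lem}

\begin{proof}
Let $J(t)$ be the vector $ty\in T_{tx}\RR^n$, mapped by $d\varphi$ and written in the parallel frame. Then
\begin{equation}\label{jacobi}
J''+R(J,x)x=0,\qquad J(0)=0,\qquad J'(0)=y .
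\end{equation}
The connection form of the frame, evaluated on $y$ at the point $x$, is $\int_0^1R(x,J(t))\,dt$. By Lemma \ref{hat}, $\|\nabla\hat g\|$ and $\|R\|$ are bounded. This gives the first two assertions.

Let $\delta\to0$. By Lemma \ref{hat}, the functions $\hat g(e_a,e_b)$ converge uniformly to $\delta_{ab}$, and along a subsequence the components of $R$ in the frame converge uniformly to the constant tensor $R^\infty=\lim R^\circ(p_i)$. So $\varphi^*\hat g$ converges uniformly to the metric given by $|J(1)|^2$, where $J$ solves \eqref{jacobi} with $R^\infty$ in place of $R$. This metric is smooth, has curvature $R^\infty$ at $0$, and is invariant under $x\mapsto-x$.

Fix $x\in\mathcal B$, and let $\varphi'$ be the chart centred at $\varphi(x)$. By lifting paths and homotopies, $\varphi'$ lifts through $\varphi$ on a ball of fixed size, and conversely. The two lifts are mutually inverse isometries between $\varphi'^*\hat g$ near $0$ and $\varphi^*\hat g$ near $x$. A subsequence converges to a distance preserving map between the two limit metrics, and such a map is smooth. It follows that the geodesic reflection at $x$ is a local isometry of the first limit metric.
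\end{proof}

From now on $w_0=1$, except where stated otherwise.

\begin{lem}\label{diam}
The diameter of $(M,\hat g)$ is at most $C$.
\end{lem}

\begin{proof}
We may assume that $r\ge1$. Apply Lemma \ref{charts} with $w_0=\kappa_1$, so that $\delta\to0$. It shows that for $j\ge1$ every limit of $R_j(p_i)/\kappa_j$, written in $g$-orthonormal bases, is a direct summand of the curvature tensor of a symmetric space. Hence it is itself such a curvature tensor. The mixed components of $R$ are bounded. So by \eqref{size} this symmetric space has no Euclidean factor, and by \eqref{hyp} its Ricci curvature is nonnegative. Its Ricci curvature is therefore positive. The points $p_i$ were arbitrary, so the Ricci tensor of $R_j$ is at least $\kappa_j/C$ everywhere. Returning to $w_0=1$, we conclude that
\[
\hat g\le C(\Ric+Cg).
\]

Let $c:[0,1]\to M$ be a minimizing geodesic of $g$. Then $|c'|\le1$, and the second variation formula gives
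\[
\int_0^1\sin^2(\pi t)\Ric(c',c')\,dt\le(n-1)\pi^2/2 .
\]
The derivative of $\Ric(c',c')$ is bounded by \eqref{hyp}. Hence $\Ric(c',c')\le C$, and so $\hat g(c',c')\le C$.
\end{proof}

The curvature of $\hat g$ involves second derivatives of $R$, over which we have no control. We therefore have to smooth $\hat g$.

\begin{lem}\label{smooth}
The metrics $\hat g$ satisfy the hypothesis of Facts \ref{facts}(a).
\end{lem}

\begin{proof}
Since $\nabla$ is torsion-free and $\|\nabla\hat g\|\le C$, the Levi-Civita connection of $\hat g$ differs from $\nabla$ by a bounded tensor. Orthonormalize the frame of Lemma \ref{charts}, and rescale the metric and the chart by $1/s$, with $s$ small. We get an orthonormal frame $e_a$ on the unit ball such that $e_a-\partial_a$, the brackets $[e_a,e_b]$ and the divergences $\operatorname{div}e_a$ are all bounded by $Cs$.

Let $u^k$ be the harmonic function with boundary values $x^k$. It solves an equation in divergence form whose coefficients are $Cs$-close to those of the Euclidean Laplacian. By perturbation of the $L^p$ estimate for the latter, $du^k-dx^k$ has $L^{2n}$-norm at most $Cs$. The smooth functions $v_a=e_au^k-\delta_a^k$ satisfy
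\[
e_av_b-e_bv_a=[e_a,e_b]u^k,\qquad\sum_ae_av_a=-\sum_a(\operatorname{div}e_a)\,e_au^k .
\]
Let $\chi$ be a fixed cut-off function equal to $1$ on the ball of radius $1/2$. The Calder\'on--Zygmund inequality bounds the derivative of $\chi v$ by its Euclidean curl and divergence. With the equations above this gives
\[
|\partial(\chi v)|_{L^{2n}}\le Cs\,|\partial(\chi v)|_{L^{2n}}+Cs .
\]
For small $s$ the first term on the right can be absorbed. By Morrey's inequality, $v$ has $C^{0,1/2}$-norm at most $Cs$ on the ball of radius $1/2$. There $(u^1,\dots,u^n)$ is a harmonic chart whose differential is $Cs$-close to the identity. The coefficients $\sum_a(e_au^k)(e_au^l)$ of the inverse metric are $Cs$-close to $\delta^{kl}$ in $C^{0,1/2}$, as required.
\end{proof}

\begin{thm}\label{bounded}
For all $n$ and $\Lambda$ there is a constant $c$ with the following property. Every closed Riemannian $n$-manifold with $d^2\Ric\ge-\Lambda$ and $d^3|\nabla R|\le\Lambda$ admits a metric of diameter $1$ whose sectional curvature lies in $[-c,c]$.
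\end{thm}

\begin{proof}
By Lemmas \ref{diam} and \ref{smooth}, every sequence of such manifolds has a subsequence for which one constant works.
\end{proof}

\begin{rem}
Topological finiteness theorems for bounded curvature and diameter therefore remain true when the upper curvature bound is replaced by a bound on $\nabla R$. For example, by \cite{PT} only finitely many diffeomorphism types in Theorem \ref{bounded} are simply connected with finite second homotopy group.
\end{rem}

\section{The limit symmetric space}

In this section and the next, $M_i$ satisfies \eqref{hyp} with $\varepsilon_i\to0$.

\begin{prop}\label{limit}
After passing to a subsequence, there are a simply connected symmetric space $X$, a closed cocompact subgroup $H\subset I(X)$ with $H^o$ nilpotent, and fibre bundles $N_i\to X$ with nilmanifold fibres and affine structure group, with the following property. The action of $H$ on $X$ lifts to a free and proper action on $N_i$ that is affine on the fibres, and $M_i$ is diffeomorphic to $H\backslash N_i$.
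\end{prop}

\begin{proof}
Fix a small $\eta>0$, depending only on $n$. Let $g_i'$ be the metrics obtained from $\hat g_i$ by Lemma \ref{smooth} and Facts \ref{facts}(a). By Lemma \ref{diam}, parts (b) and (c) apply to them. Let $g'$ be the limit metric on $\Omega$.

A subsequence of the distance functions of $\psi_i^*\hat g_i$ converges to a distance $\hat d$ on each ball of $\Omega$. The pseudogroup $\mathcal P$ acts by local isometries of $\hat d$, and $\hat d$ is $e^\eta$-bi-Lipschitz to the distance of $g'$. Near each point, $\psi_i$ lifts through a chart of Lemma \ref{charts}, as in the proof of that lemma. Since $\delta=\varepsilon_i\to0$, the space $(\Omega,\hat d)$ is locally isometric to a simply connected symmetric space. As $\Omega/\mathcal P$ is connected, this space $X$ is the same at all points.

We now use the usual developing argument. Consider the germs of local isometries from $X$ to $(\Omega,\hat d)$, modulo composition with germs in $\mathcal P$. Every class has a representative whose value lies in a fixed compact subset of $\Omega$, and this representative extends to a ball of fixed radius in $X$. By the continuation property of $\mathcal P$, two such extensions that are equivalent at one point are equivalent on the whole ball. So the classes form a covering space of $X$. Let $\sigma$ be a section of it, and put
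\[
H=\{h\in I(X):\sigma\circ h=\sigma\}.
\]
This group is closed because $\mathcal P$ is closed. The map $X\to\Omega/\mathcal P$ defined by $\sigma$ has open and closed image, so it is onto. Suppose that representatives of $\sigma$ at two points have the same value. Then they differ by a germ of an isometry of $X$. This germ extends to some $h\in I(X)$, and $h\in H$ because the sections $\sigma\circ h$ and $\sigma$ agree at one point. Thus $\sigma$ identifies the germs in $\mathcal P$ with the germs of elements of $H$. In particular, $H$ is cocompact and $H^o$ is nilpotent.

Pull back by $\sigma$ the smooth structure of $\Omega$ and the metric $g'$. We obtain a Riemannian manifold $X^\sharp$ on which $H$ acts isometrically, with $Y=H\backslash FX^\sharp$, and an equivariant $e^\eta$-bi-Lipschitz homeomorphism $X\to X^\sharp$. If $\eta$ is small enough, the centre of mass mollification of this map on a small scale is an immersion \cite{Kar}. The mollification commutes with isometries, and one scale works everywhere because $H$ is cocompact. So it is an equivariant covering map, and hence a diffeomorphism. We use it to identify $X^\sharp$ with $X$.

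The map $FX^\sharp\to Y$ is an $\Or(n)$-equivariant principal $H$-bundle. Put
\[
N_i=(FM_i\times_YFX^\sharp)/\Or(n).
\]
The first projection makes $N_i$ a principal $H$-bundle over $M_i$. The second makes it a bundle over $X$ with the same fibres as $f_i$.
\end{proof}

Let $\mathfrak h$ be the Lie algebra of $H$, and let $H^+$ be the subgroup preserving the orientation of $X$. The group $H/H^o$ is finitely generated, since $H$ is cocompact. As $X$ is simply connected, the first homology groups of the fibres of $N_i\to X$ are canonically identified with each other. Let $\rho_i$ be the representation of $H/H^o$ on this group modulo torsion.

\begin{lem}\label{transport}
The group $H$ is unimodular. If $\Ad(H)$ is bounded in $\GL(\mathfrak h)$, then, along a subsequence, there is a fixed open subgroup $H_*\subset H$ of finite index such that each $\rho_i(H_*)$ is unipotent.
\end{lem}

\begin{proof}
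Fix $z\in FX^\sharp$ over $y\in Y$. The metric of the orbit $Hz$ is a left-invariant metric on $H$. Let $h\in H^+$. A path from $z$ to $hz$ projects to a loop in $Y$, and the horizontal lift of this loop ends at $h'z$ for some $h'\in hH^o$. Horizontal transport around the loop commutes with $H$, so it is the map $kz\mapsto kh'z$. In the left trivialization its differential is $\Ad(h')^{-1}$ at every point.

Let $\tau_i$ be the horizontal transport around the same loop in the bundle $f_i$. It is a diffeomorphism of the closed manifold $f_i^{-1}(y)$, and it induces $\rho_i(h)^{-1}$ in homology. In the charts $\psi_i$, both the metrics and the maps $f_i$ converge smoothly. We can follow the horizontal lift starting at any point of $f_i^{-1}(y)$ through a bounded number of charts, and the transition maps subconverge to elements of $\mathcal P$. Hence the singular values of $d\tau_i$ converge uniformly to those of $\Ad(h')^{-1}$.

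The mean value of $|\det d\tau_i|$ is $1$, so $|\det\Ad(h')|=1$. Since $H^o$ is nilpotent and $H^+$ has index at most two, $H$ is unimodular.

Give $H_1(f_i^{-1}(y);\RR)$ the stable norm. The operator norm of $\rho_i(h)^{-1}$ is then at most $\max|d\tau_i|$. If $\Ad(H)$ is bounded, Lemma \ref{lattice} applies to $H^+/H^o$. The kernel of $\rho_i$ modulo $3$ has bounded index in this finitely generated group. So it is independent of $i$ along a subsequence, and we take its preimage as $H_*$.
\end{proof}

\section{Structure results for almost symmetric manifolds}

Write $X=\RR^a\times X'$ with $X'=X_+\times X_-$. Then
\[
I(X)=(\RR^a\rtimes\Or(a))\times L,\qquad L=I(X_+)\times I(X_-).
\]
Let $\pr:H\to L$ be the projection and $U$ the closure of its image. Let $\tilde U$ be the closure of the image of $H$ in $\Or(a)\times L$. Put
\[
T=U^o,\qquad\tilde T=\tilde U^o,\qquad H_0=H\cap(\RR^a\rtimes\tilde T).
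\]
Since $\Or(a)$ is compact, $U$ and $T$ are the images of $\tilde U$ and $\tilde T$. The subgroup $H_0$ is open and normal in $H$. Let $V\subset\RR^a$ be the orthogonal complement of the space of vectors fixed by $\tilde T$. The next lemma uses standard arguments from the theory of lattices.

\begin{lem}\label{group}
\begin{enumerate}[\upshape(i)]
\item The image of $H$ in $I(X_-)$ is discrete, and $\tilde T$ is a torus in $\Or(a)\times I(X_+)$. In particular, $T$ is a torus in $I(X_+)$.
\item $H_0$ is cocompact in $\RR^a\rtimes\tilde T$ and contains the translations by $V$.
\item $H^o\subset\RR^a\times T$, and $\Ad(H)$ is bounded in $\GL(\mathfrak h)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By a theorem of Auslander \cite[Theorem 8.24]{Ra}, if a closed subgroup has solvable identity component, then so does the closure of its image modulo a closed connected solvable normal subgroup. Hence $\tilde T$ is solvable. The image of $\tilde U$ in $I(X_-)$ is closed, and its identity component is the image of $\tilde T$. Since $H$ is unimodular and cocompact, it has finite covolume in $I(X)$. So the image of $\tilde U$ has finite covolume in $I(X_-)$. By the Borel density theorem \cite[Chapter V]{Ra}, its Lie algebra is an ideal of the Lie algebra of $I(X_-)$. This ideal is solvable, hence zero. Thus $\tilde T$ is a closed connected solvable subgroup of the compact group $\Or(a)\times I(X_+)$.

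(ii) As $\tilde T$ is open in $\tilde U$, the image of $H_0$ is dense in $\tilde T$, and the product of $H$ and $\RR^a\rtimes\tilde T$ is the closed group $\RR^a\rtimes\tilde U$. This gives cocompactness.

The closed subgroup $W=H\cap V$ of $V$ is normalized by $H_0$, and therefore by $\tilde T$. The connected group $\tilde T$ acts trivially on the discrete group $W/W^o$, but fixes no nonzero vector of $V/W^o$. So $W$ is a linear subspace. All commutators of $H_0$ lie in $W$. Hence $H_0$ acts on the affine space $\RR^a/(V^\perp+W)$ through an abelian group, and this action is cocompact. By density, the linear part of some element does not have the eigenvalue $1$. This element has a unique fixed point, which is then fixed by the whole group. Cocompactness forces $W=V$.

(iii) The nilpotent Lie algebra $\mathfrak h$ contains $V$ as an ideal. It acts on $V$ by skew-symmetric nilpotent maps, hence trivially. It also acts trivially on $V^\perp$. So $H^o\subset\RR^a\times T$. The adjoint action of $I(X)$ on the Lie algebra of $\RR^a\times I(X_+)$ factors through a compact group.
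\end{proof}

\begin{lem}\label{base}
Let $H_*\subset H$ be open and of finite index. There are an open normal subgroup $H'\subset H$ of finite index, contained in $H_*$, and a torsion-free cocompact lattice $\Gamma\subset L$, normal in $U$, with the following properties.
\begin{enumerate}[\upshape(i)]
\item $\Gamma$ centralizes $T$, and the closure of $\pr(H')$ is $T\times\Gamma$. We write $\pr(h)=t(h)\gamma(h)$ for $h\in H'$.
\item The action $h(x,s)=(hx,t(h)s)$ of $H'$ on $X\times T$ is free and proper.
\item The map $(v,x',s)\mapsto\Gamma s^{-1}x'$ makes $H'\backslash(\RR^a\times X'\times T)$ a principal torus bundle over $B=\Gamma\backslash X'$. The torus action is normalized by the maps
\begin{equation}\label{maps}
[x,s]\mapsto[x,st],\qquad[x,s]\mapsto[hx,\pr(h)s\pr(h)^{-1}]\qquad(t\in T,\ h\in H).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z=(\RR^a/V)\times T$. By Lemma \ref{group}(ii), the natural homomorphism $H_0\to Z$ has closed and cocompact image. Let $S$ be the quotient torus. The group $H$ acts on $Z$ by automorphisms, through its linear parts on $\RR^a/V$ and by conjugation on $T$. This action preserves the image of $H_0$ and is bounded on the Lie algebra. So $H$ acts on $S$ through a finite group.

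By Lemma \ref{group}(iii), the image of $H$ in $\Or(a)$ is a quotient of $H/H^o$, so it is finitely generated. The group $H/H_0$ is finitely generated too. It is linear, because it embeds in the normalizer of $\tilde T$ in $\Or(a)\times L$ modulo $\tilde T$, which is the product of a compact group and $I(X_-)$. By Selberg's lemma, both groups have torsion-free subgroups of finite index. Hence there is an open normal subgroup $H''\subset H$ of finite index, contained in $H_*$, that acts trivially on $S$ and has torsion-free images in $\Or(a)$ and in $H/H_0$.

The identity component of the centralizer of $T$ in $L$ is the product of a compact group and $I(X_-)^o$. It has finite index in the normalizer of $T$. We can write it as $TL_1$, where $L_1$ is closed, connected, invariant under that normalizer, and has finite intersection with $T$. Then $U\cap L_1$ is discrete and normal in $U$, and $T(U\cap L_1)$ has finite index in $U$. So $U\cap L_1$ is a cocompact lattice in $L$. Choose a torsion-free characteristic subgroup $\Gamma$ of finite index in it that lies in the closure of $\pr(H'')$. Then $T\Gamma=T\times\Gamma$ is open, normal and of finite index in $U$. The group $H'=H''\cap\pr^{-1}(T\Gamma)$ satisfies (i).

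The action in (ii) is proper because the action on $X$ is. Suppose that $h\in H'$ fixes a point. Then $t(h)=1$, and $\gamma(h)$ fixes a point of $X'$, so $\gamma(h)=1$. As $h$ lies in a compact subgroup of $H$, a power of $h$ lies in $H^o$. The image of $h$ in $\Or(a)$ therefore has finite order, and so is trivial. Thus $h$ is a translation with a fixed point, and $h=1$.

Let $H_0'$ be the kernel of the surjection $\gamma:H'\to\Gamma$. Its image in $H/H_0=\tilde U/\tilde T$ comes from the compact group $\tilde U\cap(\Or(a)\times T)$. This image is finite, and hence trivial. So $H_0'=H'\cap H_0$. This group contains $V$, and the quotient of $Z$ by its image is a torus $S'$ that covers $S$. In particular, $H'$ acts trivially on $S'$.

Use $(v,s)\in Z$ and $y=s^{-1}x'\in X'$ as coordinates on $(\RR^a/V)\times X'\times T$. An element $h\in H'$ acts by $(v,s,y)\mapsto(hv,t(h)s,\gamma(h)y)$. Dividing first by $H_0'$, we find
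\[
H'\backslash(X\times T)=\Gamma\backslash(S'\times X'),
\]
where $\Gamma$ acts on $S'$ by translations. This is a principal $S'$-bundle over $B$. The maps \eqref{maps} send $(v,s,y)$ to $(v,st,t^{-1}y)$ and to $(hv,\pr(h)s\pr(h)^{-1},\pr(h)y)$. Both normalize the translations of $Z$.
\end{proof}

\begin{thm}\label{main}
For all $n$ and $\Lambda$ there are $\varepsilon>0$ and $c$ such that every $(\Lambda,\varepsilon)$-symmetric $n$-manifold is diffeomorphic to a model $P/A$ in which $A$ has at most $c$ components.
\end{thm}

\begin{proof}
We may assume that $\Lambda>0$. If the theorem fails, there is a sequence $M_i$ satisfying \eqref{hyp} with $\varepsilon_i\to0$ such that $M_i$ is not diffeomorphic to a model in which $A$ has at most $i$ components. Apply Proposition \ref{limit}. By Lemma \ref{group}(iii), we can take $H_*$ as in Lemma \ref{transport}, and then $H'$ and $\Gamma$ as in Lemma \ref{base}. These groups do not depend on $i$. Fix a large $i$ and write $N=N_i$.

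We first turn $N\to X$ into a torus tower. Let $\mathfrak n$ be the Lie algebra of the fibre. Affine maps respect the lower central series of $\mathfrak n$, so this series divides $N\to X$ into a sequence of affine torus bundles. The translation groups of the fibres form local systems of tori on $X$. These are trivial because $X$ is simply connected. So the bundles are principal, and $H$ acts by automorphisms of the resulting tower.

The group $H'$ acts unipotently on $\mathfrak n/[\mathfrak n,\mathfrak n]$, which is the first real homology of the fibre. Hence it acts unipotently on all quotients of the lower central series. By Kolchin's theorem, each structure torus is exhausted by the ascending sequence of subtori obtained by taking the identity component of the fixed set of $H'$, dividing by it, and repeating. These subtori are $H$-invariant because $H'$ is normal. Refining accordingly, we get a torus tower
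\[
N=N^{(l)}\to\dots\to N^{(1)}=X
\]
on which $H$ acts by automorphisms, and such that $H'$ commutes with all structure groups.

The group $U/\Gamma$ is compact, has identity component $T$, and acts isometrically on $B$. Let $A$ be the closure of the image of the homomorphism
\[
\theta:H\to H/H'\times U/\Gamma,\qquad\theta(h)=(hH',\pr(h)\Gamma).
\]
By Lemma \ref{base}(i), $A^o=T$ and $A/A^o=H/H'$. Let $H$ act on $A$ by left multiplication through $\theta$, and put
\[
P_j=H\backslash(N^{(j)}\times A)=H'\backslash(N^{(j)}\times T)\quad(1\le j\le l),\qquad P_0=B .
\]
By Lemma \ref{base}(ii), $P_j\to P_{j-1}$ is a principal torus bundle for $j\ge2$. By Lemma \ref{base}(iii), so is $P_1\to B$. Thus $P=P_l$ is a torus tower over $B$.

An element $b\in A$ acts on $P_j$ by $[\nu,a]\mapsto[\nu,ab^{-1}]$. The projection to $B$ is $[\nu,a]\mapsto a^{-1}\Gamma x'$, where $x'\in X'$ lies under $\nu$. So $b$ induces its natural isometry of $B$. The group $A$ is generated by $T$ and $\theta(H)$. On $H'\backslash(N^{(j)}\times T)$ these act by the formulas \eqref{maps}, with $\nu$ in place of $x$. Hence $A$ acts by automorphisms of the tower.

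Finally, $P$ is the principal $A$-bundle associated with the principal $H$-bundle $N\to M_i$. So $A$ acts freely on $P$, and $P/A=M_i$. The number of components of $A$ is the index of $H'$ in $H$, which does not depend on $i$. This is a contradiction.
\end{proof}

\section{Classification in the aspherical and simply connected cases}

For aspherical manifolds Theorem \ref{main} has a converse. As for almost flat manifolds, one sufficiently good metric implies the existence of arbitrarily good ones.

\begin{thm}\label{asph}
For a closed aspherical $n$-manifold $M$ the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $M$ is almost symmetric.
\item For some $\Lambda$, the manifold $M$ has a $(\Lambda,\varepsilon)$-symmetric metric, where $\varepsilon=\varepsilon(n,\Lambda)$ is the constant of Theorem \ref{main}.
\item $M$ is diffeomorphic to a model $P/A$ with $A$ finite and $B$ of noncompact type or a point.
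\end{enumerate}
\end{thm}

\begin{proof}
Clearly (i) implies (ii). Theorem \ref{main} and Lemma \ref{asphmodel} show that (ii) implies (iii). By Lemma \ref{converse}, (iii) implies (i).
\end{proof}

In the simply connected case the tower can be replaced by a compact homogeneous space.

\begin{thm}\label{simply}
For all $n$ and $\Lambda$ there is $\varepsilon>0$ such that every simply connected $(\Lambda,\varepsilon)$-symmetric $n$-manifold is diffeomorphic to $P/T_1$. Here $P$ is a principal torus bundle over a simply connected symmetric space of compact type, a compact group of automorphisms acts transitively on $P$, and $T_1$ is a torus in this group that acts freely.
\end{thm}

\begin{proof}
As before, it suffices to consider a sequence $M_i=H\backslash N_i$ as in Proposition \ref{limit}. Since $N_i$ is connected and $M_i$ is simply connected, $H$ is connected. By Lemma \ref{group}(iii), $H\subset\RR^a\times T$. By cocompactness, $X_-$ is a point and $H$ projects onto $\RR^a$. The kernel $T_1$ of this projection is compact and connected, so it is a torus. Hence $M_i=P/T_1$, where $P$ is the restriction of $N_i$ to $\{0\}\times X_+$.

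Let $\Delta$ be the fundamental group of the fibre of $f_i$. The components of $FM_i$ have cyclic fundamental group. The kernel of $\Delta\to\pi_1(FM_i)$ is the image of $\pi_2(Y)$, and so it is central. Hence $\Delta$ is abelian. Thus $P\to X_+$ is a principal torus bundle, and the connected group $T_1$ commutes with its structure group.

Choose a $T_1$-invariant connection on $P$. By adding an invariant $1$-form, we can make its curvature harmonic, and hence invariant under $I(X_+)^o$. As $X_+$ is simply connected, every element of $I(X_+)^o$ lifts to an automorphism of the principal bundle preserving the connection. These lifts form a compact group that is transitive on $P$ and contains $T_1$.
\end{proof}

\begin{cor}
For every $n$ there is $\varepsilon>0$ with the following property. Let $M$ be a complete, simply connected Riemannian $n$-manifold, and let $\lambda(p)$ be the smallest eigenvalue of the Ricci tensor at $p$. If $\lambda>0$ and $|\nabla R|\le\varepsilon\lambda^{3/2}$ at every point, then $M$ is compact and satisfies the conclusion of Theorem \ref{simply}.
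\end{cor}

\begin{proof}
The function $\lambda^{-1/2}$ is Lipschitz with constant $c(n)\varepsilon$. Rescale so that $\lambda(p)=1$ at some point $p$. If $\varepsilon$ is small, then $1/2\le\lambda\le2$ on the ball of radius $2\pi\sqrt n$ around $p$. By Myers' argument, a minimizing geodesic in this ball has length less than $2\pi\sqrt n$. So the ball is all of $M$, and $d^3|\nabla R|\le c'(n)\varepsilon$.
\end{proof}

\section{Examples from circle quotients and mapping tori}

\begin{exa}\label{circle}
(\textbf{The torus is needed.}) Let $M_k$ be the quotient of the symmetric space $S^5\times\SU(3)$ by the free isometric circle action
\[
z\cdot(x,u)=(z^kx,\,u\diag(z,z^{-1},1)).
\]
Compare the sequences $(S^3\times S^3)/S^1$ in \cite{BLS}. The manifold $M_k$ is simply connected and homogeneous under $\SU(3)\times\SU(3)$. It has nonnegative curvature, and its diameter is bounded independently of $k$. The generator of the action, divided by $k$, converges to the Hopf field of $S^5$. So on a local transversal the quotient metrics converge smoothly to that of $\mathbb CP^2\times\SU(3)$. Hence $M_k$ is $(0,\varepsilon_k)$-symmetric with $\varepsilon_k\to0$.

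We claim that $M_k$ is not homotopy equivalent to a model with $A$ finite. We use rational cohomology. The Euler class $e$ of $S^5\times\SU(3)\to M_k$ is nonzero, because the total space is simply connected. It is pulled back from the Aloff--Wallach space $\SU(3)/S^1$, whose fourth Betti number is zero. So $e^2=0$. Moreover, $\pi_4(M_k)=\pi_4(S^5\times\SU(3))=0$.

Consider a simply connected model with $A$ finite and $\pi_4=0$. Then $A$ is trivial. We can refine the tower to a sequence of circle bundles, and all its stages are simply connected. Since $\pi_4(B)=0$, the symmetric space $B$ has no factor $S^2$. The K\"ahler classes of the irreducible Hermitian factors form a basis of $H^2(B)$, and they all have nonzero square. So the cup product $S^2H^2\to H^4$ is injective for $B$.

This property passes to the total space of a circle bundle over a simply connected base. Indeed, if $e'$ is the Euler class, the Gysin sequence shows that $H^2$ of the total space is $H^2/\langle e'\rangle$, and that the kernel of the pull-back on $H^4$ is $e'H^2$. Hence every nonzero class in $H^2(P)$ has nonzero square. This proves the claim.
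\end{exa}

\begin{exa}\label{dehn}
(\textbf{The Ricci bound is needed.}) Let $(\Sigma,g_0)$ be a closed hyperbolic surface of genus $3$. Take a simple closed geodesic, of length $\ell$, that cuts off a piece of genus $2$. It has a collar on which $g_0=dr^2+\cosh^2r\,ds^2$, with $s\in\RR/\ell\ZZ$. Let $\chi(r)$ be a smooth function that is $0$ near one end of the collar and $1$ near the other. For $\vartheta\in\RR$ put
\[
g_\vartheta=dr^2+\cosh^2r\,\bigl(ds+\vartheta\ell\chi'(r)\,dr\bigr)^2
\]
on the collar, and $g_\vartheta=g_0$ elsewhere. All these metrics are hyperbolic. The Dehn twist $\phi(r,s)=(r,s+\ell\chi(r))$ satisfies $\phi^*g_\vartheta=g_{\vartheta+1}$. Let $M$ be its mapping torus, that is, the quotient of $\Sigma\times\RR$ by $(x,\vartheta+1)\sim(\phi(x),\vartheta)$.

Let $\Sigma'$ be the component of genus $2$ of the complement of the collar. Choose loops $c_1,c_2,c_3$ in $\Sigma'$ with a common base point $o$, and closed $1$-forms $\beta_1,\beta_2,\beta_3$ supported in $\Sigma'$, such that $\int_{c_j}\beta_k=\delta_{jk}$. For an integer $m\ge2$ define a metric on $M$ by
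\[
g^{(m)}=g_\vartheta+m^8(d\vartheta+\beta)^2,\qquad\beta=m^{-1}\beta_1+m^{-2}\beta_2+m^{-3}\beta_3 .
\]
Away from the collar it is locally isometric to $H^2\times\RR$, because $\beta$ is closed. Over the collar, with $t=m^4\vartheta$, it equals $g_{t/m^4}+dt^2$. Locally this differs from a product metric on $H^2\times\RR$ by $O(m^{-4})$ in $C^3$. So $|\nabla R|\le Cm^{-4}$.

Every point is at bounded distance from the circle $\{o\}\times\RR/\ZZ$. A lift of $c_j$ on which $d\vartheta+\beta$ vanishes has bounded length and changes $\vartheta$ by $-m^{-j}$. Using each of the three loops at most $m$ times, we get within $m^{-3}$ of any prescribed value of $\vartheta$. The remaining arc of the circle has length at most $m$. Hence $d\le Cm$, and
\[
d^3|\nabla R|\le C/m\to0 .
\]

However, $M$ is not a model. Suppose that it were. Since $M$ is aspherical, Lemma \ref{asphmodel} shows that a finite cover of $M$ is hyperbolic or is a principal circle bundle. The first is impossible, because $\pi_1(M)$ contains $\ZZ^2$. In the second case a subgroup of finite index in $\pi_1(\Sigma)\rtimes\ZZ$ has a nontrivial central element. Conjugation by this element is the identity on a subgroup of finite index in $\pi_1(\Sigma)$. Roots in $\pi_1(\Sigma)$ are unique, so it is the identity on all of $\pi_1(\Sigma)$. This is impossible, because $\pi_1(\Sigma)$ has trivial centre and $\phi$ has infinite order in its outer automorphism group.
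\end{exa}

\begin{rem}
The constants in Theorem \ref{main} come from a compactness argument and are not effective. We do not claim that every model with $A^o$ nontrivial is almost symmetric. The fundamental group in Example \ref{dehn} has exponential growth, and we do not know whether the Ricci bound can be omitted in Theorem \ref{simply}.
\end{rem}

\end{document}
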